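\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Ho}{{\rm H}}
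\newcommand{\git}{/\!/}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newtheorem{lemma}{Lemma}

\title[Closedness of the Space of Divergences]
{Closedness of the Space of Divergences\\ for Actions of Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a real reductive group $G$ act on a smooth affine variety $X$, with finitely
many orbits in each fibre of the quotient map. We prove that the homology of $G$
with coefficients in the Schwartz functions, or in the test functions, on $X$ is
Hausdorff in every degree. In particular, a function annihilated by all invariant
distributions is a finite sum of divergences, and not merely a limit of such sums.
This applies to adjoint actions, symmetric spaces and graded Lie algebras.

It follows that every trace on the convolution algebra $C_c^\infty(G)$ of a
connected reductive algebraic group, continuous or not, factors through the
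operator traces in the tempered representations.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\bG$ is a reductive algebraic group over $\R$, possibly disconnected,
and $\bX$ is a smooth affine $\bG$-variety over $\R$. Their real points are written
$G$ and $X$, and likewise for other bold letters. We fix a Cartan decomposition
$G=K\exp\fp$, $\fg=\fk\oplus\fp$, and a continuous finite-dimensional complex
representation $F$ of $G$. The modules of interest are
\begin{equation}\label{E}
E=\cS(X)\otimes F\qquad\text{and}\qquad E=C_c^\infty(X)\otimes F .
\end{equation}
Here $\cS(X)$ consists of the restrictions of Schwartz functions under a closed
embedding of $\bX$ in a vector space. The space of \emph{divergences} is
$$D(E)=\fg E+\sum_{g\in G}(g-1)E .$$
A linear functional on $E$ is \emph{invariant} if it vanishes on $D(E)$. The
continuous invariant functionals are the invariant distributions (tempered ones in
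the first case), and their common kernel is the closure of $D(E)$. They therefore
determine all invariant functionals precisely when $D(E)$ is closed.

The same question arises in higher degrees. Let $\eta_i$ be an orthonormal basis of
$\fp$ for a $K$-invariant inner product, and let $\iota_i$ be contraction with
$\eta_i$ in $\Lambda\fp$. The homology $\Ho_q(G,E)$ is that of the complex
\begin{equation}\label{complex}
C_q(E)=(\Lambda^q\fp\otimes E)^K,\qquad \partial=\sum_i\iota_i\otimes\eta_i .
\end{equation}
For Schwartz functions this is the Schwartz homology of Chen and Sun
\cite[Theorem 7.7]{CS}. It is Hausdorff if and only if $\partial$ has closed range.

The problem of deciding which functions are divergences goes back to Herz
\cite{He}, and the closedness of their span was studied further by Barra \cite{Ba}.
For general smooth actions it fails. A linear flow of Liouville slope on the
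two-torus has no invariant distributions except the multiples of Haar measure, yet
some smooth functions of mean zero are not derivatives along the flow.

For algebraic actions the problem marks a difference between $p$-adic and real
harmonic analysis. On a reductive $p$-adic group, theorems of Harish-Chandra and
Kazhdan show that a test function with vanishing orbital integrals, or with
vanishing characters, is a sum of commutators \cite[Theorem 0]{Ka}. On a real
group, the theorem of Bouaziz \cite{Bo} only shows that it is a limit of such sums.
Accordingly the cocenter is identified with the space of orbital integrals in the
non-archimedean case alone, see e.g.\ \cite{Luo}. In the same way, Sakellaridis
\cite{Sa} obtains the Schwartz space of a real quotient stack from a complex by
dividing by the \emph{closure} of the boundaries.

The closest earlier work is that of Aizenbud, Gourevitch, Kr\"otz and Liu
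\cite{AGKL} (see also their erratum), which concerns actions with finitely many
orbits. Chen and Sun \cite{CS} prove that homology is Hausdorff for relatively
projective modules and whenever it is finite-dimensional. Geng and Xue \cite{GX}
treat homological theta lifts. These results do not apply to the conjugation action
of a noncompact semisimple group, which has a continuum of orbits, is not proper,
and has infinite-dimensional homology.

We solve the problem for the following class of actions. Extending Kac's term for
representations, we call $\bX$ \emph{visible} if each complex fibre of the quotient
map $\bX\to\bX\git\bG$ contains finitely many $\bG(\C)$-orbits. Examples are the
action of $\bG$ on itself and on its Lie algebra, the action of a symmetric subgroup
on the corresponding symmetric space \cite{Ri}, and Vinberg's representations
attached to graded Lie algebras \cite{Vi}. We do not know whether visibility can be
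dropped; the proof reduces that question to linear actions.

Parts of the argument parallel the proof by Maniccia, Schrohe and Seiler \cite{MSS} that
the Kontsevich--Vishik trace is unique, which in turn draws on \cite{FGLS}. They
localize, expand a symbol into homogeneous terms, and use Euler's relation
\begin{equation}\label{euler}
\sum_{k=1}^n\partial_{\xi_k}(\xi_ka)=(n+\xi\cdot\nabla)\,a
\end{equation}
to write these terms as divergences outside a compact set. Divergences then turn
into commutators. Here the expansion is the Taylor expansion transverse to the
nilpotent orbits, and \eqref{euler} is replaced by the identity \eqref{L}, in which
the moment map plays the part of $\xi$. Descent along Luna slices for Schwartz
functions is taken from Aizenbud and Gourevitch \cite{AG3}, and the filtration by
orbits and transverse jets from \cite{AGKL,CS}. Homotopy operators built from a flow
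of a similar kind were used for $\mathfrak{sl}_2$ by M\u{a}rcu\c{t} and Zeiser
\cite{MZ}.

\medskip\noindent{\bf Theorem.}
{\it Let $\bX$ be visible, and let $E$ be either of the modules \eqref{E}.
\begin{itemize}
\item[\rm(a)] $\Ho_q(G,E)$ is Hausdorff for every $q$.
\item[\rm(b)] $D(E)$ is closed. More precisely, let $\xi_i$ be a basis of $\fg$ and
let $g_j\in K$ represent the components of $G$. If all continuous invariant
functionals vanish on $f\in E$, then there are $f_i,f'\in E$ with
$$f=\sum_i\xi_if_i+\sum_j(g_jf'-f').$$
\item[\rm(c)] Let $\bG$ be connected. For $f\in C_c^\infty(G)$ the following are
equivalent:
\begin{itemize}
\item[\rm(i)] $\tr\pi(f)=0$ for all irreducible tempered representations $\pi$;
\item[\rm(ii)] all regular semisimple orbital integrals of $f$ vanish;
\item[\rm(iii)] $f$ is a finite sum of commutators $u*w-w*u$ with
$u,w\in C_c^\infty(G)$.
\end{itemize}
Thus every linear trace on $C_c^\infty(G)$ factors through
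$f\mapsto(\tr\pi(f))_\pi$.
\end{itemize}}

\section{Proof}

We begin with (a). Steps 1--4 deal with Schwartz functions, and Step 5 with test
functions. For a Nash $G$-manifold $U$ we abbreviate $C(\cS(U)\otimes F)$ to $C(U)$,
and we call $U$ \emph{good} if the homology of $C(U)$ is Hausdorff for every $F$.
The Cartan decomposition shows that every $F$ has moderate growth, so the results of
\cite{CS} apply. Averaging over $K$ shows that the functor $E\mapsto C(E)$ is exact.
The following known facts will be used.

\begin{itemize}
\item[(F1)] If $U'\subset U$ is open and semialgebraic, then $\cS(U')$ is the closed
subspace of functions in $\cS(U)$ that are flat on $U\setminus U'$. Finite open
semialgebraic covers admit tempered partitions of unity \cite[\S5]{AG1}.

\item[(F2)] Let $\cO\subset U$ be a closed Nash submanifold, and let $\cS_k$ consist
of the functions in $\cS(U)$ vanishing to order $k$ on $\cO$. Then
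$\cS(U)/\cS(U\setminus\cO)=\varprojlim\cS(U)/\cS_k$, and $\cS_k/\cS_{k+1}$ is the
space of Schwartz sections of the $k$-th symmetric power of the conormal bundle of
$\cO$ \cite[\S8]{CS}.

\item[(F3)] For a Nash subgroup $H\subset G$, Shapiro's lemma gives topological
isomorphisms $\Ho_q(G,\ind_H^GE_0)\cong\Ho_q(H,E_0\otimes\delta)$, where $\ind$ is
Schwartz induction and the character $\delta$ is trivial for unimodular $H$
\cite[Theorem 7.5]{CS}. Schwartz sections over $G/H$, and Schwartz functions on
$G\times_HN$, are such induced modules (\cite[Proposition 6.7]{CS},
\cite[\S3]{GX}). Hence the Schwartz sections of an equivariant bundle of finite
rank over an orbit have finite-dimensional homology. Also, $G\times_HN$ is good if
$H$ is reductive and $N$ is a good representation of $H$.

\item[(F4)] An open semialgebraic subset of $\R^r$ carries a proper Nash function
$\rho\ge1$. A continuous semialgebraic function on a locally closed semialgebraic
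set is bounded by a constant times a power of any proper continuous semialgebraic
function $\ge1$ \cite[\S\S2.6, 2.7]{BCR}. A semialgebraic local homeomorphism is
injective on each member of some finite open semialgebraic cover \cite[\S9.3]{BCR}.
A surjective Nash submersion has Nash sections over the members of some finite open
semialgebraic cover \cite[Theorem 2.4.3]{AG2}.

\item[(F5)] A real algebraic representation $V$ has an inner product for which $K$
acts orthogonally and $\fp$ symmetrically. If $\langle\eta x,x\rangle=0$ for all
$\eta\in\fp$, then $\bG(\C)x$ is closed \cite{RS}. This applies to a point of minimal
norm in the closure of any $G$-orbit.
\end{itemize}

We fix an equivariant closed embedding of $\bX$ in a representation $\bV$, and
homogeneous generators $p=(p_1,\dots,p_r)$, of positive degrees, of the real
invariant polynomials on $\bV$. Their restrictions embed $\bQ=\bX\git\bG$ in affine
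$r$-space. For an open semialgebraic $B\subset\R^r$ we put $X_B=X\cap p^{-1}(B)$.

\step{Step 1. Two lemmas on Fr\'echet spaces.}

\begin{lemma}\label{lift}
Let $P$ be a continuous linear map of Fr\'echet spaces with closed range, and let
$\lambda_n\ge1$. If the $f_n$ lie in the range and $\lambda_n^\nu f_n\to0$ for all
$\nu$, then $f_n=Pu_n$, where $\lambda_n^\nu u_n\to0$ for all $\nu$.
\end{lemma}

\begin{proof}
By metrizability there are $\nu_n\to\infty$ with $\lambda_n^{\nu_n}f_n\to0$. By the
open mapping theorem this null sequence is the image of a null sequence $w_n$. Take
$u_n=\lambda_n^{-\nu_n}w_n$.
\end{proof}

\begin{lemma}\label{ext}
Let $0\to\cA\to\cB\to\cC\to0$ be an exact sequence of complexes of Fr\'echet spaces.
Suppose that $\cA$ has Hausdorff homology, and that $\cC=\varprojlim\cC^k$ for a
sequence of Fr\'echet complexes $\cC^k$ with finite-dimensional homology and
surjective transition maps. Then $\cB$ has Hausdorff homology.
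\end{lemma}

\begin{proof}
A continuous map of Fr\'echet spaces whose range has finite codimension has closed
range, so $\Ho_q(\cC^k)$ is Hausdorff. A tower of finite-dimensional spaces satisfies
the Mittag-Leffler condition. Therefore the continuous map
$\Ho_q(\cC)\to\varprojlim\Ho_q(\cC^k)$ is bijective. It follows that $\Ho_q(\cC)$ is
Hausdorff, hence Fr\'echet, and that this map is a topological isomorphism. Closed
subspaces and Hausdorff quotients of a product of lines are products of lines. Thus
$\Ho_q(\cC)\cong\C^I$ with $I$ at most countable.

Next, every continuous linear map from $\C^I$ to a Fr\'echet space has closed range.
To see this we may divide by the kernel and assume the map injective. The continuous
functionals on the target then pull back to a subspace of the dual $\C^{(I)}$ which
separates the points of $\C^I$, and so is all of $\C^{(I)}$. Hence the map is a
topological embedding, and its range is complete. In particular, the continuous
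connecting map $\delta:\Ho_{q+1}(\cC)\to\Ho_q(\cA)$ has closed range.

Now let $b\in\cB_q$ be a limit of boundaries. We denote images in $\cC$ by a bar. As
$\partial\cC$ is closed, $\bar b$ is a boundary. After subtracting a boundary from $b$
we may assume $b\in\cA_q$. Write $b=\lim\partial b_n$. Then $\partial\bar b_n\to0$,
and the open mapping theorem for $\cB_{q+1}\to\partial\cC_{q+1}$ gives $b_n'\to0$ with
$\partial\bar b_n'=\partial\bar b_n$. The cycles $\partial(b_n-b_n')$ lie in $\cA_q$,
converge to $b$, and have classes in the range of $\delta$. So the class of $b$ is in
the range of $\delta$, which means that $b$ is a boundary in $\cB$.
\end{proof}

\step{Step 2. Localization over the quotient.}
Visibility is not assumed in this step or the next. All sets $B$ and $\Omega$ are open
and semialgebraic, and $G$ acts trivially on $\R^k$.

\begin{lemma}\label{loc}
{\rm(i)} If $X_B$ is good and $B'\subset B$, then $X_{B'}$ is good.

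{\rm(ii)} If $X_{B_1},\dots,X_{B_l}$ are good, so is their union.

{\rm(iii)} If $U\times\R^k$ is good, so is $U$. The converse holds if $U$ is a
representation.

{\rm(iv)} If $\Omega\subset\R^r\times\R^k$ and $(X\times\R^k)_\Omega$ is good, then
$X_{\pr\Omega}$ is good, where $\pr$ is the projection to $\R^r$.
\end{lemma}

\begin{proof}
Multiplication by a function of $p$ commutes with $K$ and with $\partial$.

(i) Let $\rho,\rho'\ge1$ be proper Nash functions on $B$ and $B'$, and put
$\omega=(1+|x|^2)\,\rho\circ p$. Choose algebraic vector fields $Y_i$ spanning the
tangent spaces of $X$. By (F4), the topologies of $\cS(X_B)$ and $\cS(X_{B'})$ are
given by the seminorms
$$\sup\,\omega^\nu|Y^\alpha f|\qquad\text{and}\qquad
\sup\,(\omega\cdot\rho'\circ p)^\nu|Y^\alpha f|,$$
where $Y^\alpha$ runs over the monomials in the $Y_i$. Take
$\theta,\tilde\theta\in C_c^\infty(0,\infty)$ with $\tilde\theta\theta=\theta$ and
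$\sum_{n\ge0}\theta(2^{-n}t)=1$ for $t\ge1$. Put
$$\chi_n=\theta(2^{-n}\rho'\circ p),\qquad
\tilde\chi_n=\tilde\theta(2^{-n}\rho'\circ p).$$
On the supports of these functions, $\rho'\circ p$ is comparable to $2^n$. By (F4),
each of their derivatives is bounded by a constant times a power of $2^n\omega$,
uniformly in $n$.

Let $f\in C(X_{B'})$ be a limit of boundaries. Then $\chi_nf$ is a limit of boundaries
in $C(X_B)$, hence a boundary there, and $2^{n\nu}\chi_nf\to0$ for all $\nu$.
Lemma \ref{lift} gives $u_n\in C(X_B)$ with $\partial u_n=\chi_nf$ and
$2^{n\nu}u_n\to0$ for all $\nu$. The series $u=\sum\tilde\chi_nu_n$ converges in
$C(X_{B'})$, and $\partial u=\sum\chi_nf=f$.

(ii) Let $\chi_j$ be a tempered partition of unity on $B=\bigcup B_j$ subordinate to
the $B_j$. By (F1), multiplication by $\chi_j\circ p$ is a continuous chain map
$C(X_B)\to C(X_{B_j})$. If $f$ is a limit of boundaries, each $(\chi_j\circ p)f$ is
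therefore a boundary, and so is their sum $f$.

(iii) Tensoring with a test function of integral one, and integrating over $\R^k$,
exhibit $C(U)$ as a retract of $C(U\times\R^k)$. This proves the first statement. If
$U$ is a representation, the Hermite expansion in $\R^k$ identifies $C(U\times\R^k)$
with the complex of rapidly decreasing sequences in $C(U)$. The converse then follows
from Lemma \ref{lift}.

(iv) By (F4) and (ii) it suffices to show that $X_B$ is good whenever there is a Nash
map $\sigma:B\to\R^k$ with graph in $\Omega$. Apply (F4) to the reciprocal of the
distance from $(b,\sigma(b))$ to the complement of $\Omega$. We get a Nash function
$\varepsilon>0$ on $B$ such that the tube
$$\Omega'=\{(b,t):b\in B,\ |t-\sigma(b)|<\varepsilon(b)\}$$
lies in $\Omega$. By (i), $(X\times\R^k)_{\Omega'}$ is good. The map
$$(x,t)\mapsto\Bigl(x,\ \sigma(p(x))+\varepsilon(p(x))\,t/\sqrt{1+|t|^2}\Bigr)$$
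is an equivariant Nash diffeomorphism from $X_B\times\R^k$ onto it. Now use (iii).
\end{proof}

\step{Step 3. Reduction to slice representations.}
Call $x\in X$ \emph{semisimple} if $\bG(\C)x$ is closed. Its stabilizer $\bG_x$ is
then reductive, and acts on the slice $N_x=T_xX/\fg x$. By (F5), every nonempty fibre
of $p|_X$ contains a semisimple point.

An equivariant morphism $\bW\to\bY$ of affine $\bG$-varieties is \emph{strongly
\'etale} if $\bW\git\bG\to\bY\git\bG$ is \'etale and $\bW\to\bY$ is its base change.
Luna's fundamental lemma \cite[II.2]{Lu} says the following for smooth $\bW$ and
$\bY$. Suppose that the morphism is \'etale at $w$, and maps the orbit of $w$
injectively, and that this orbit and its image are closed. Then the morphism is
strongly \'etale on $\{s\ne0\}$, for some invariant $s$ with $s(w)\neq0$. If all data
are real, we may replace $s$ by $s\bar s$ and so take $s$ real.

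\begin{lemma}\label{slice}
If $N_x$ is good for $G_x$ at every semisimple $x\in X_B$, then $X_B$ is good.
\end{lemma}

\begin{proof}
To control functions at infinity we need finitely many charts. We obtain them from
slices that are enlarged in the direction of the fixed points of the stabilizer.

Let $x\in X_B$ be semisimple, and $\bH=\bG_x$. Decompose the $\bH$-module $\fg/\fh$ as
$\ft\oplus\fm$, where $\ft$ is the subspace of $\bH$-fixed vectors. By complete
reducibility there is an $\bH$-equivariant real linear map
$$\ell=(\ell_0,\ell_1):V\to\ft\oplus\fm,\qquad
\ell(\xi x)=\xi\bmod\fh\quad(\xi\in\fg).$$
The component $\ell_1$ vanishes on $\bV^\bH$, and its restriction to $\bX$ is a
submersion at $x$. For a suitable real $\bH$-invariant $s$ with $s(x)\ne0$, the affine
variety
$$\bS=\{y\in\bX:\ \ell_1(y)=0,\ s(y)\neq0\}$$
is therefore smooth. It contains a Zariski neighbourhood of $x$ in $\bX^\bH$. Its
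tangent space $T$ at $x$ is isomorphic to $\ft\oplus N_x$. Let $\Pi:V\to T$ be an
$\bH$-equivariant projection. Put $\bW=\bG\times_\bH\bS$ and
$\bY=\bG\times_\bH\mathbf T$, and consider the morphisms
\begin{equation}\label{maps}
\begin{aligned}
\bW&\to\bX\times\ft, & [g,y]&\mapsto(gy,\ell_0(y)),\\
\bW&\to\bY, & [g,y]&\mapsto[g,\Pi(y-x)].
\end{aligned}
\end{equation}
The second is \'etale at $[1,x]$. The differential of the first at this point is
$$\fg/\fh\oplus T\ni(\xi,z)\mapsto(\xi x+z,\ \ell_0z).$$
On its kernel we have $\ell z=0$, hence $\xi=\ell(\xi x)=0$ and $z=0$. As the
dimensions agree, the first morphism is \'etale at $[1,x]$ too. Both map the closed
orbit of $[1,x]$ injectively onto a closed orbit. After changing $s$ we may thus
assume that both are strongly \'etale.

The real points of $\bG x$ form finitely many $G$-orbits $Gx_i$, and the $x_i$ are
semisimple points of $X_B$. Since $\bY$ is the product of $\ft$ with the normal bundle
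of $\bG x$, the manifold $Y$ is the disjoint union of the spaces
$G\times_{G_{x_i}}(N_{x_i}\times\ft)$. It is good by Lemma \ref{loc}(iii) and (F3).

On real points, the two \'etale maps of quotients induced by \eqref{maps} are
semialgebraic local homeomorphisms. By (F4), $(\bW\git\bG)(\R)$ is covered by finitely
many open semialgebraic sets $O$ on which both are injective. The morphisms
\eqref{maps} are base changes of these maps. They therefore give equivariant Nash
diffeomorphisms from the part of $W$ over $O$ onto sets of the form
$(X\times\ft)_\Omega$ and $Y_{B'}$. The latter is good by Lemma \ref{loc}(i). Hence
$X_{\pr\Omega}$ is good by Lemma \ref{loc}(iv). Note that the finitely many sets
$\pr\Omega$ obtained in this way cover $p(S)$.

The stabilizers of closed orbits fall into finitely many $\bG(\C)$-conjugacy classes
\cite{Lu}. The real members of the class of $\bH$ correspond to the real points of
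$\bG/N_\bG(\bH)$, which form finitely many $G$-orbits. So, up to conjugation by $G$,
only finitely many groups $\bH$ occur. For each of them, the semisimple points of
$X_B$ with stabilizer $\bH$ form a subset of the Noetherian space $\bX^\bH$, and are
covered by finitely many of the varieties $\bS$. Altogether, finitely many sets
$\pr\Omega$ cover $p(X_B)$. Parts (ii) and (i) of Lemma \ref{loc} show that $X_B$ is
good.
\end{proof}

We also record that the slices of a visible variety are visible. Indeed, strongly
\'etale morphisms identify fibres of the quotient maps. By \eqref{maps}, the fibres
of the quotient map of $N_x\otimes\C$ over a Zariski neighbourhood of the origin
therefore contain finitely many orbits. Every other fibre is a scalar multiple of
one of these.

\step{Step 4. Expansion along the nilpotent orbits.}
By Lemma \ref{slice}, assertion (a) for Schwartz functions follows once we know that
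every visible representation $V$ of a reductive group $\bG$ is good. We prove this by
induction on the pair formed by $\dim\bG$ and the number of components of $\bG(\C)$,
ordered lexicographically.

By Lemma \ref{loc}(iii) we may assume that $\bG$ fixes no nonzero vector. Let
$\cN=p^{-1}(0)\subset V$ be the null cone. A semisimple point outside $\cN$ has a
proper subgroup of $\bG$ as its stabilizer, and its slice is visible. By induction
and Lemma \ref{slice}, $U_0=V\setminus\cN$ is good. (For the trivial group, $U_0$ is
empty.)

By visibility, $\cN$ consists of finitely many $G$-orbits $\cO_1,\dots,\cO_l$, which
we list in order of decreasing dimension. Then
$U_j=U_0\cup\cO_1\cup\dots\cup\cO_j$ is open, and $\cO_j$ is a closed Nash
submanifold of $U_j$. Consider the exact sequence
$$0\to C(U_{j-1})\to C(U_j)\to\cC\to0 .$$
By (F2), $\cC$ is the inverse limit of the complexes
$\cC^k=C\bigl((\cS(U_j)/\cS_k)\otimes F\bigr)$ of truncated Taylor expansions along
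$\cO_j$. Each $\cC^k$ is a finite extension of the complexes formed by the
homogeneous terms of these expansions. Those terms are Schwartz sections of bundles
of finite rank over the orbit $\cO_j$, so $\cC^k$ has finite-dimensional homology by
(F3). Lemma \ref{ext} now shows that $U_j$ is good if $U_{j-1}$ is. Hence $V=U_l$ is
good, and (a) holds for Schwartz functions.

\step{Step 5. Euler's relation and compact supports.}
We claim that a compactly supported chain $f$ which is a boundary in $C(X)$ is the
boundary of a compactly supported chain. This will complete the proof of (a): the
boundaries in $C(C_c^\infty(X)\otimes F)$ then form the preimage of the closed
subspace $\partial C(X)$ under the continuous inclusion.

Let $f=\partial u$. We extend $u$ to a $K$-invariant Schwartz chain on $V$, and
multiply it by $\chi\circ p$, where $\chi\in C_c^\infty(\R^r)$ equals one on
$p(\supp f)$. Then we still have $\partial u=f$ on $X$, and $u$ is supported in
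$p^{-1}(Z)$ for a compact set $Z$.

With the inner product from (F5), define on $V\setminus0$
$$m_i(x)=\frac{\langle\eta_ix,x\rangle}{|x|^2},\qquad
v(x)=\sum_im_i(x)\,\eta_ix,\qquad h=-\sum_im_i\,\eta_i\wedge{}.$$
The operator $h$ raises the degree of chains by one and commutes with $K$. An element
$\eta\in\fp$ acts on $F$-valued functions as $-(\eta x)\cdot\nabla+F(\eta)$. From
$\iota_i(\eta_j\wedge\cdot)+\eta_j\wedge\iota_i=\delta_{ij}$ we obtain
\begin{equation}\label{L}
L:=\partial h+h\partial=v\cdot\nabla+A(x),
\end{equation}
where
$$A(x)=-\sum_im_i(x)F(\eta_i)
+\sum_{i,j}\bigl((\eta_ix)\cdot\nabla m_j(x)\bigr)\,\iota_i(\eta_j\wedge\cdot).$$
Both $v$ and $A$ are smooth on $V\setminus0$, and homogeneous of degrees one and zero.
As in \eqref{euler}, it remains to invert the Euler operator $L$ near infinity.

The flow $\Phi_t$ of $v$ is complete on $V\setminus0$ and tangent to the $G$-orbits,
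so it preserves $X$ and $p$. It satisfies
$$\frac d{dt}\log|\Phi_tx|=\sum_im_i(\Phi_tx)^2 .$$
A nonzero point of the null cone of $V$ does not have a closed complex orbit. By (F5),
$\sum m_i^2$ thus has a positive minimum on the unit vectors of the null cone. If
$p(x)\in Z$ and $|x|\to\infty$, then $p(x/|x|)\to0$. Consequently there are $c>0$ and
$R\geq1$ with
\begin{equation}\label{escape}
|\Phi_tx|\ge e^{ct}|x|\qquad\text{for } p(x)\in Z,\ |x|>R,\ t\ge0 .
\end{equation}
We enlarge $R$ so that $f$ vanishes for $|x|>R$.

Define $M_t(x)$ by $\frac d{dt}M_t(x)=M_t(x)A(\Phi_tx)$ and $M_0=1$. Then
\begin{equation}\label{ode}
\frac d{dt}\bigl(M_t(x)\,z(\Phi_tx)\bigr)=M_t(x)\,(Lz)(\Phi_tx)
\end{equation}
for every smooth chain $z$. On $\{|x|>R\}$, the matrix $A$ and all derivatives of $A$
and $v$ are bounded. By Gronwall's inequality, $M_t$ and each $x$-derivative of $M_t$
and of $\Phi_t$ grow at most exponentially in $t$, uniformly on this set. Together
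with \eqref{escape} and the rapid decay of $u$, this shows that
$$w(x)=-\int_0^\infty M_t(x)\,u(\Phi_tx)\,dt,\qquad|x|>R,$$
is smooth, and rapidly decreasing with all its derivatives. It is supported in
$p^{-1}(Z)$. The identity $M_{s+t}(x)=M_s(x)M_t(\Phi_sx)$ and \eqref{ode} give $Lw=u$.

Conversely, let $z$ be a rapidly decreasing solution of $Lz=0$, supported in
$p^{-1}(Z)$, on $\{|x|>R\}$ or on its intersection with $X$. Then $M_t(x)z(\Phi_tx)$
is constant in $t$ by \eqref{ode} and tends to zero by \eqref{escape}, so $z=0$. This
uniqueness shows first that $w$ is $K$-invariant. On $K$-invariant chains we have
$\partial^2=0$, so that $L$ commutes with $\partial$. Hence
$L\partial w=\partial u=0$ on $X\cap\{|x|>R\}$, and uniqueness gives $\partial w=0$
there. By \eqref{L},
$$u=\partial hw\qquad\text{on }X\cap\{|x|>R\}.$$
Choose a smooth radial function $\psi$ which vanishes near $\{|x|\le R\}$ and equals
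one for $|x|\geq2R$. Then $u'=u-\partial(\psi hw)$ has compact support in $X$, and
$\partial u'=f$. This proves the claim, and with it (a).

\medskip
We turn to (b). For $f\in E$ let $f_0$ and $\bar f$ be the averages of $f$ over the
identity component $K^0$ and over $K$. Let $\Delta=\sum\kappa_i^2$, $\kappa_i\in\fk$,
be a bi-invariant Laplacian on $K^0$, and let $\gamma\in L^1(K^0)$ be its Green
function, so that $\Delta\gamma=\delta_1-1$. If $d$ is the number of components of
$G$, then
\begin{equation}\label{avg}
f-f_0=\Delta\int_{K^0}\gamma(k)\,kf\,dk\ \in\fk E,\qquad
f_0-\bar f=\frac1d\sum_j(f_0-g_jf_0).
\end{equation}

Let $\tau$ be a continuous functional on $E^K=C_0(E)$ that vanishes on
$\partial C_1(E)$. The functional $e\mapsto\tau(\bar e)$ on $E$ is $K$-invariant. It
vanishes on $\fp E$, because the average of $\eta e$ is the boundary of the average of
$\eta\otimes e$. Being continuous, it is invariant under $G=K\exp\fp$.

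If $f$ is as in (b), we conclude that $\tau(\bar f)=0$ for all such $\tau$. By (a) and
the Hahn--Banach theorem, $\bar f\in\partial C_1(E)\subset\fp E$. Adding the two
identities \eqref{avg} gives the asserted formula for $f$. In particular $D(E)$ is the
common kernel of the continuous invariant functionals, and so is closed.

\medskip
Finally we prove (c). The implication from (iii) to (i) is the trace property of
$f\mapsto\tr\pi(f)$. Regular semisimple orbital integrals are given by a Fourier
inversion formula in terms of tempered characters \cite[Theorem 4.1]{Ar}, so (i)
implies (ii).

Assume (ii). By Bouaziz \cite[Th\'eor\`eme 3.2]{Bo}, every conjugation-invariant
distribution on $G$ factors through the orbital integrals, and therefore vanishes
on $f$. The conjugation action of $\bG$ on itself is visible, since a reductive group
has finitely many unipotent classes. By (b), $f$ is a finite sum of terms
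$$\xi*e-e*\xi\qquad\text{and}\qquad\delta_g*e*\delta_{g^{-1}}-e,$$
with $e\in C_c^\infty(G)$, $g\in G$, and $\xi\in\fg$ regarded as a distribution
supported at the identity. By the theorem of Dixmier and Malliavin \cite{DM}, each $e$
is a finite sum of products $u*w$ of test functions. For $e=u*w$ we have
\begin{align*}
\xi*e-e*\xi&=[\xi*u,\,w]+[w*\xi,\,u],\\
\delta_g*e*\delta_{g^{-1}}-e&=[\delta_g*u,\,w*\delta_{g^{-1}}]+[w,u].
\end{align*}
All entries of these commutators lie in $C_c^\infty(G)$, so (iii) holds. A linear
trace therefore vanishes on the kernel of $f\mapsto(\tr\pi(f))_\pi$, which is the last
assertion of the theorem. \qed

\end{document}
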